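\documentclass{article}
\usepackage{latexsym}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\def\grpz{{\mathbb Z}}
\def\hh{{\hat h}}
\def\ev{{\cal E}_n}
\def\qed{{\hfill $\Box$}}
\title{Cutoff for every modulus in a two-dimensional
Chung-Diaconis-Graham random process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
The mixing time of the Chung-Diaconis-Graham random process is known
asymptotically for almost all moduli, but some moduli are much slower. We
consider processes $X_{m+1}=A_mX_m+b_m\pmod q$ where the pairs $(A_m,b_m)$
are i.i.d. and take finitely many values in $GL_2(\grpz)\times\grpz^2$. We
show that if the matrices generate a non-elementary group and the noise is
non-degenerate, then no modulus is exceptional. As $q\to\infty$ through all
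integers, there is a cutoff at a time given by two entropies and a Lyapunov
exponent. The group may have infinite index, and the noise may be arbitrarily
weak. We also locate the cutoff for a typical starting point.
\end{abstract}

\section{Introduction}

Chung, Diaconis, and Graham~\cite{cdg} introduced the process
\[
X_{m+1}=2X_m+b_m\pmod q,
\]
with $q$ odd and $b_m$ uniform on $\{-1,0,1\}$, as a noisy version of a
congruential generator. The distance of a probability $P$ on a finite set $S$
from the uniform distribution $U$ is measured by
\[
\|P-U\|={1\over 2}\sum_{s\in S}|P(s)-1/|S||.
\]
They raised the possibility that $(1+o(1))\log_2q$ steps make this distance
small for almost all odd $q$. Hildebrand~\cite{hil} showed that $1.004\log_2q$
steps are too few, and Eberhard and Varj\'u~\cite{ev} found the correct
constant $1.01136\dots$, which comes from an entropy. The words ``almost all''
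cannot be dropped, since $q=2^t-1$ needs order $\log q\log\log q$
steps~\cite{cdg}.

Versions for vectors were studied in \cite{asci}, \cite{hm}, and \cite{dm}.
For a fixed hyperbolic matrix, Dubail and Massouli\'e~\cite{dm} prove the
bounds $O(\log q\log\log q)$ for all admissible $q$ and $O(\log q)$ for almost
all of them. They point out that with suitable random matrices, expansion in
the sense of Margulis~\cite{margulis} gives $O(\log q)$ for all $q$. Expansion
does not determine the constant, and it does not imply a cutoff~\cite{ls}. We
shall find the constant and prove a cutoff for every modulus.

Let $(A_m,b_m)$, $m=0,1,2,\dots$, be i.i.d. with finitely many possible values
in $GL_2(\grpz)\times\grpz^2$. We call these pairs the steps. Let
\[
X_{m+1}=A_mX_m+b_m\pmod q,
\]
and let $P_m^x$ be the law of $X_m$ on $(\grpz/q\grpz)^2$ when $X_0=x$. For
$i\le j$, put
\[
A_{i,j}=A_{j-1}\cdots A_i,\qquad Y_{i,j}=\sum_{k=i}^{j-1}A_{k+1,j}b_k,
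\]
computed over the integers, so that $X_j=A_{i,j}X_i+Y_{i,j}\pmod q$. We assume
the following throughout.
\begin{itemize}
\item[(A)] The group generated by the possible values of $A_0$ is
non-elementary, that is, it has no cyclic subgroup of finite index.
Equivalently, its Zariski closure contains $SL_2$.
\item[(B)] For some $k$, the differences $y-y'$, where $(g,y)$ and $(g,y')$ are
possible values of $(A_{0,k},Y_{0,k})$ with the same $g$, generate $\grpz^2$.
\end{itemize}
Logarithms are to base $2$, and $H$ denotes Shannon entropy. Define
\[
\chi=\lim_{m\to\infty}{E\log\|A_{0,m}\|\over m},\quad
h=\lim_{m\to\infty}{H(A_{0,m})\over m},\quad
\hh=\lim_{m\to\infty}{H(A_{0,m},Y_{0,m})\over m}.
\]
The limits exist by subadditivity and do not involve $q$. Put
\[
\kappa=\min(\hh,\ \chi+h/2).
\]

\begin{theorem}
\label{mainthm}
Let $\epsilon>0$, and let $q\to\infty$ through all positive integers.

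(a) If $m\ge(1+\epsilon)(2\log q)/\kappa$, then $\max_x\|P_m^x-U\|\to0$.

(b) If $m\le(1-\epsilon)(2\log q)/\kappa$, then $\|P_m^0-U\|\to1$.
\end{theorem}

Thus there is a cutoff at $(2\log q)/\kappa$. From most starting points, the
entropy alone gives the answer.

\begin{theorem}
\label{typical}
Let $\epsilon>0$, and let $q\to\infty$ through all positive integers.

(a) If $m\ge(1+\epsilon)(2\log q)/\hh$, then $q^{-2}\sum_x\|P_m^x-U\|\to0$.

(b) If $m\le(1-\epsilon)(2\log q)/\hh$, then $\min_x\|P_m^x-U\|\to1$.
\end{theorem}

The sharpness of the counting bound, which fails for the original process,
holds for some of these processes and for every modulus.

\begin{corollary}
\label{example}
Let $x_{m+1}=a_mx_m-x_{m-1}+c_m\pmod q$, where the $a_m$ are uniform on
$\{5,6\}$, the $c_m$ are uniform on $\{-1,0,1\}$, and all are independent. As
$q\to\infty$ through all positive integers, the pair $(x_m,x_{m-1})$ has a
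cutoff at $\log_6(q^2)$ from every starting point.
\end{corollary}

The theorems also cover simple random walk on the Schreier graphs of
$\Gamma\ltimes\grpz^2$ acting on $(\grpz/q\grpz)^2$, for every non-elementary
$\Gamma$ and every finite symmetric generating set containing the identity.
These graphs are expanders. Cutoff is known for Ramanujan graphs~\cite{lp},
and under other nearly optimal conditions on the spectrum \cite{bl}, \cite{gk}.
Here we need only a spectral gap of unspecified size, and, unlike~\cite{ev},
we do not average over $q$.

The lower bounds explain the formula for $\kappa$, so we prove them first.

\section{Proof of the Lower Bounds}

We use standard facts on random matrix products; see \cite{bougerol}. By
Furstenberg's theorem, $\chi>0$. Almost surely there is a line $\vartheta_i$
whose nonzero vectors satisfy $|A_{i,i+m}v|=2^{-\chi m+o(m)}$, while
$\|A_{i,i+m}\|$ and the images of the vectors off this line grow like
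$2^{\chi m+o(m)}$. The line depends only on the steps from $i$ on, and
$\vartheta_j=A_{i,j}\vartheta_i$. Its law $\nu$ has no atoms.

For a discrete random variable $Z$, let $\iota(Z)$ be $-\log P(Z=z)$ evaluated
at $z=Z$. Define $\iota(Z\mid{\cal F})$ in the same way from the conditional
probability.

\begin{proposition}
\label{shape}
Write $g=A_{0,m}$ and $Y=Y_{0,m}$. Almost surely, as $m\to\infty$:

(i) $g=g'D$, where $D$ multiplies $\vartheta_0$ by $2^{-\chi m}$ and
$\vartheta_0^\perp$ by $2^{\chi m}$, and $\|g'\|,\|g'^{-1}\|\le2^{o(m)}$.

(ii) Both $g^{-1}Y$ and $Y$ have length at most $2^{\chi m+o(m)}$, and
$g^{-1}Y$ is within $2^{o(m)}$ of $\vartheta_0$.

(iii) $\iota(g)=hm+o(m)$ and $\iota(g,Y)=\hh m+o(m)$.

(iv) $|ge_1|=2^{\chi m+o(m)}$, where $e_1=(1,0)$.
\end{proposition}

{\it Proof of Proposition~\ref{shape}}: Let $v$ be a unit vector in
$\vartheta_0$. The matrix $g'=gD^{-1}$ sends $v$ and $v^\perp$ to vectors of
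length at most $2^{o(m)}$, and $|\det g'|=1$. This gives (i). We have
$g^{-1}Y=\sum_{i<m}A_{0,i+1}^{-1}b_i$. The $i$-th term has length at most
$2^{\chi i+o(i)}$, and its distance from $\vartheta_0$ is
$|\det(b_i,A_{0,i+1}v)|$, which is summable. Together with (i), this gives
(ii). Part (iii) is the Shannon theorem for random walks on groups
\cite[Theorem 2.1]{kv}, applied to the linear and the affine group. Part (iv)
holds because almost surely $e_1\notin\vartheta_0$.\qed

The distance $\|P_m^x-U\|$ does not increase with $m$, so in the lower bounds
we may assume that $m\to\infty$. By (iii), with probability approaching $1$,
the pair $(A_{0,m},Y_{0,m})$ lies in a fixed set of size $2^{\hh m+o(m)}$.
Hence so does $X_m$, whatever the starting point. If
$m\le(1-\epsilon)(2\log q)/\hh$, this size is $o(q^2)$. This proves
Theorem~\ref{typical}(b).

Now let $X_0=0$ and $j=\lfloor m/2\rfloor$. Then
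\[
X_m=A_{j,m}\left(Y_{0,j}+A_{j,m}^{-1}Y_{j,m}\right)\pmod q.
\]
With probability approaching $1$, the matrix $A_{j,m}$ lies in a fixed set of
size $2^{hm/2+o(m)}$, and the integer vector in parentheses has length at most
$2^{\chi m/2+o(m)}$. So $X_m$ lies in a fixed set of size
$2^{(\chi+h/2)m+o(m)}$. The two counts together prove
Theorem~\ref{mainthm}(b).\qed

\section{Overview of the Proof of Theorem~\protect\ref{mainthm}}

Put $n=\lceil\log q\rceil$. We shall treat two cases at once. In Case I,
$X_0=x$ and $t_0=2/\kappa$. In Case II, $t_0=2/\hh$ and
\[
X_0=x+Ve_1,\qquad V=\sum_{0\le i<n/K}d_i2^{Ki},
\]
where $K$ is a fixed positive integer and the $d_i$ are fair bits, independent
of each other and of the steps. Case II is needed only for
Theorem~\ref{typical}. Most of the work goes into the following proposition.

\begin{proposition}
\label{key}
In both cases, for each $\epsilon>0$,
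$P\left(\iota(X_{\lfloor t_0n\rfloor})\le(2-\epsilon)n\right)\to0$ as
$q\to\infty$, uniformly in $x$.
\end{proposition}

Given this, a spectral gap finishes the mixing in $O(\epsilon n)$ further
steps. This way of finishing is standard; see \cite{ozawa}, for example.

To prove the proposition, we follow the entropy $nF(s,t)$ of the square of
side $2^{sn}$ which contains the process at time $tn$. The number
$u=-\partial F/\partial s$ lies between $0$ and $2$ and is a dimension at that
scale. A product of $\ell n$ matrices turns a square into a long thin
rectangle. A projection theorem shows that this makes $F$ grow at the rate
$\chi\min(u,2-u)$. The product itself has entropy $h\ell n$, and we must show
that this is not lost through coincidences mod $q$. The noise ensures that
$u>0$. If $0<u<2$, then the distribution is locally a union of thin tubes, and
few directions pass through a typical point. The direction nearly determines
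the recent matrices, so their entropy is not lost. The remaining possibility,
that $u=2$ at all relevant scales, already gives enough entropy. Comparing $F$
with a piecewise linear function completes the proof.

Projection theorems were brought into the study of random walks on tori by
Bourgain, Furman, Lindenstrauss, and Mozes~\cite{bflm}, and B\'enard and
He~\cite{bh} use rectangles to prove the growth of dimension. Those arguments
need only some gain, whereas we need the exact rate. Marstrand-type theorems
for fractal measures on directions were proved recently in \cite{os} and
\cite{cswz}. We give a direct proof of the form that we need
(Proposition~\ref{proj}). It uses the product structure inside a tube, as in
Orponen~\cite{orponen}, and a theorem of Li~\cite{li}. The argument with tubes
is an entropy version of Wolff's hairbrush argument~\cite{wolff}.

\section{Three Preliminary Lemmas}

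\begin{lemma}
\label{entropies}
We have $h\le2\chi$ and $h<\hh\le h+\chi$.
\end{lemma}

\begin{lemma}
\label{gap}
There exist $j$ and $\lambda_0<1$, independent of $q$, such that the $j$-step
transition operator has norm at most $\lambda_0$ on the functions of mean zero
in $\ell^2((\grpz/q\grpz)^2)$.
\end{lemma}

\begin{lemma}
\label{condition}
Let ${\cal B}_n$ be events with probabilities bounded away from $0$. For each
$j=1,2,\dots$, let $(I_{n,j})_n$ be a tight sequence of real random variables.
Then, along a subsequence, there exist constants $r_j$ and events
$\ev\subseteq{\cal B}_n$ with $P(\ev)\ge1/n$ such that $I_{n,j}\to r_j$
uniformly on $\ev$ for each $j$. If $I_{n,j}\to0$ in probability, then $r_j=0$.
\end{lemma}

{\it Proof of Lemma~\ref{entropies}}: There are $O(R^2)$ matrices of norm at
most $R$ in $GL_2(\grpz)$, so $h\le2\chi$. Given $g=A_{0,m}$, the bounds on
$|Y|$ and $|g^{-1}Y|$ in Proposition~\ref{shape} confine $Y$ to a rectangle
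with sides $2^{\chi m+o(m)}$ and $2^{o(m)}$. So $\hh\le h+\chi$.

To show that $\hh>h$, we may group the steps into blocks and assume that $k=1$
in (B). Let ${\bf A}=(A_0,A_1,\dots)$, $u_m=H(Y_{0,m}\mid{\bf A})$, and
$Z_m=A_{0,m}^{-1}Y_{0,m}$. Then $\hh-h\ge\liminf u_m/m$. Since
$H(Z_m\mid{\bf A},b_0)=u_{m-1}$, the difference $u_m-u_{m-1}$ is the mutual
information $I(b_0;Z_m\mid{\bf A})$. For a unit vector $v\in\vartheta_0$, the
numbers $\det(Z_m,v)$ converge almost surely to
\[
\zeta=\sum_{i\ge0}\pm\det(b_i,A_{0,i+1}v),
\]
where the signs depend only on ${\bf A}$. By lower semicontinuity,
$\liminf(u_m-u_{m-1})\ge I(b_0;\zeta\mid{\bf A})$. Given ${\bf A}$, the terms
of this series are independent. The vector $A_0v$ spans $\vartheta_1$, which is
independent of $A_0$ and has no atoms. So, with positive probability, two
possible values of $b_0$ give different first terms. No probability on the
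line is invariant under a nonzero translation, and thus
$I(b_0;\zeta\mid{\bf A})>0$.\qed

{\it Proof of Lemma~\ref{gap}}: This is the usual argument for relative
property (T); see \cite{margulis} and \cite{burger}. Suppose the lemma is
false. Then there are unit vectors $f_j$ of mean zero, for some moduli $q_j$,
whose images under the $j$-step operator have norms approaching $1$. The same
then holds for the $i$-step operator, for each fixed $i$. Hence, if $\gamma$
and $\gamma'$ are possible $i$-step affine maps, then
$\|f_j\circ\gamma'\gamma^{-1}-f_j\|_2\to0$.

View $|\hat f_j|^2$ as a probability on ${\mathbb R}^2/\grpz^2$ with no mass at
$0$. By (B), the $f_j$ are asymptotically invariant under the translations by
$\grpz^2$, so these probabilities concentrate near $0$. Lift them to
${\mathbb R}^2\setminus\{0\}$, project them to the projective line, and take a
weak limit. Let $\Gamma'$ be the group generated by all $g'g^{-1}$, where $g$
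and $g'$ are possible products of the same length. The limit is invariant under
the transpose of $\Gamma'$. By Furstenberg's lemma, this transpose is finite or
preserves a set of one or two lines. So the Zariski closure of $\Gamma'$ does
not contain $SL_2$. But $A\Gamma'A^{-1}\subseteq\Gamma'$ for each possible
value $A$ of $A_0$, and so by (A) this closure is normalized by $SL_2$. It
follows that $\Gamma'\subseteq\{\pm I\}$. Then all values of $A_0$ agree up to
sign, contrary to (A).\qed

{\it Proof of Lemma~\ref{condition}}: Along a subsequence, the conditional laws
of $(I_{n,j})_j$ given ${\cal B}_n$ converge on ${\mathbb R}^{\mathbb N}$. Take
$(r_j)$ in the support of the limit. For each fixed $k$, the event that
${\cal B}_n$ occurs and $|I_{n,j}-r_j|<1/k$ for all $j\le k$ has probability
bounded away from $0$ for large $n$. Let $k$ tend to infinity slowly with
$n$.\qed

Whenever we apply Lemma~\ref{condition}, we include among the $I_{n,j}$ the
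largest error term in Proposition~\ref{shape} for $m\le Cn$, divided by $n$.
Here $C$ is a large constant. The proposition then holds everywhere on $\ev$
with errors $o(n)$. We write $P^*=P(\,\cdot\mid\ev)$, and we write $E^*$ and
$H^*$ for expectation and entropy under $P^*$. Note that
\begin{equation}
\label{transfer}
0\le E^*\iota(Z\mid{\cal F})-H^*(Z\mid{\cal F})\le\log n,
\end{equation}
since this difference is a conditional relative entropy of $P^*$ with respect
to $P$. The symbol $\iota$ always refers to $P$.

We say that some data {\it nearly determine} $Z$ if, on $\ev$, they leave at
most $2^{o(n)}$ possible values for $Z$. The conditional entropy $H^*$ of $Z$
given these data is then $o(n)$.

\section{Probabilities of Long Rectangles}

Let $X$ be a random point of $[0,2^n)^2$, independent of the steps. For
$0\le s\le1$, let $[X]_s$ be the dyadic square of side $2^{\lfloor sn\rfloor}$
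containing $X$. For $0\le\xi,\eta\le1$, the $(\xi,\eta)$ grid of a line is the
dyadic grid of rectangles with sides $2^{\lfloor\xi n\rfloor}$ parallel to the
line and $2^{\lfloor\eta n\rfloor}$ perpendicular to it. Let $R_{\xi,\eta}$ be
the rectangle containing $X$ in the $(\xi,\eta)$ grid of $\vartheta_0$.

\begin{proposition}
\label{proj}
Fix $0\le\eta\le\xi\le1$ and $\epsilon>0$. With probability approaching $1$ as
$n\to\infty$, uniformly in the law of $X$,
\[
\iota(R_{\xi,\eta}\mid\vartheta_0)\ge
\min_{\eta\le s\le\xi}\{\iota([X]_s)+(s-\eta)n\}-\epsilon n.
\]
\end{proposition}

We use the following result of Li~\cite[Theorem 1.5]{li}. There exists
$\epsilon_0>0$ with this property. Let $\tau$ be large, and let $\varphi$ and
$r$ be real functions on the projective line with $|r|\le1$,
$\|\varphi\|_{C^2}+{\rm Lip}(r)\le\tau^{\epsilon_0}$, and
$|\varphi'|\ge\tau^{-\epsilon_0}$ on the support of $r$. Then
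\begin{equation}
\label{decay}
\left|\int e^{i\tau\varphi}r\,d\nu\right|\le\tau^{-\epsilon_0}.
\end{equation}
Li proves this for the stationary measure of a Zariski dense law on
$SL_2({\mathbb R})$ with an exponential moment. Our $\nu$ is stationary for the
law of $A_{0,N}^{-1}$, where $N$ is the first positive time with
$\det A_{0,N}=1$, and this law has the required properties.

Suppose that Proposition~\ref{proj} fails. Apply Lemma~\ref{condition} to the
events on which it fails and to the variables
$\iota(R_{\xi,\eta}\mid\vartheta_0)/n$ and $\iota([X]_s)/n$ for all rational
$\xi$, $\eta$, and $s$ in $[0,1]$. These variables are tight, since each
partition has $2^{O(n)}$ relevant cells. By (\ref{transfer}), the limit of the
first is
\[
G(\xi,\eta)=\lim_{n\to\infty}H^*(R_{\xi,\eta}\mid\vartheta_0)/n.
\]
Thus $G$ extends to a function on $[0,1]^2$ which is non-increasing and
$1$-Lipschitz in each variable. Squares of equal size in two grids nearly
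determine each other, so the limit of $\iota([X]_s)/n$ is $G(s,s)$. The grids
are nested, so our variables are monotone in $\xi$, $\eta$, and $s$. Hence the
convergence on $\ev$ is uniform over all real $\xi$, $\eta$, and $s$. Since
conditioning reduces entropy,
\begin{equation}
\label{submod}
G(\xi,\eta)-G(\xi',\eta)\mbox{ is non-decreasing in $\eta$ whenever }\xi<\xi'.
\end{equation}

\begin{lemma}
\label{flux}
Suppose that $0<\eta<\xi<1$ and that $G$ is differentiable at $(\xi,\eta)$. Put
$\alpha=-\partial G/\partial\eta$ and $\beta=-\partial G/\partial\xi$ at this
point. Then $\alpha=1$ or $\beta=0$.
\end{lemma}

{\it Proof of Lemma~\ref{flux}}: Suppose that $\alpha<1$ and $\beta>0$. Fix a
small $\epsilon>0$. Choose $0<w<\eta$ so that $G(\xi-y,\eta-x)$ is within
$\epsilon w$ of $G(\xi,\eta)+\alpha x+\beta y$ for $0\le x,y\le w$. Put
$\rho=2^{-\lfloor wn\rfloor}$. We write $\lesssim$ for an inequality which
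holds for large $n$ up to a factor $\rho^{-O(\epsilon)}$, with an absolute
constant in the exponent. Let $\pi$ be the law of $X$ multiplied by
$2^{G(\xi,\eta)n}$.

Let $m=\lfloor(\xi-\eta)n/(2\chi)\rfloor$, and let $\omega$ denote the first
$m$ steps. Let $\omega'$ and $\omega''$ be two independent continuations, and
let $\vartheta'$ and $\vartheta''$ be the resulting values of $\vartheta_0$. By
the Cauchy-Schwarz inequality, both $(X,\omega,\omega')$ and
$(X,\omega,\omega'')$ lie in $\ev$ with probability at least $n^{-2}$. Fix
$\omega$ and $\omega''$ for which the conditional probability is at least
$n^{-2}$. The points $z$ with $(z,\omega,\omega'')\in\ev$ meet at most
$2^{G(\xi,\eta)n+o(n)}$ rectangles of the $(\xi,\eta)$ grid of $\vartheta''$.
So one such rectangle $R$ has the following property. If
\[
S=\{z\in R:(z,\omega,\omega'')\in\ev\},\qquad
S'=\{z\in S:(z,\omega,\omega')\in\ev\},
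\]
then $E\pi(S')\ge2^{-o(n)}$, where the expectation is over $\omega'$.

Choose coordinates $(x,y)$ in which $R$ is the unit square and $\vartheta''$ is
vertical. For $\rho\le r,r'\le1$, a dyadic $r$ by $r'$ rectangle which meets
$S$ has $\pi$-measure $r^\alpha r'^\beta$, up to a factor
$\rho^{\pm O(\epsilon)}$. Let $\pi_1$ put mass $\rho^\alpha$ at the left
endpoint of each dyadic interval of length $\rho$ whose column meets $S$.
Define $\pi_2$ in the same way, with rows and mass $\rho^\beta$. Comparing the
measures of wide and narrow columns, and of wide and narrow rows, gives
\begin{equation}
\label{frostman}
\pi_1(I)\lesssim|I|^\alpha,\qquad\pi_2(I)\lesssim|I|^\beta
\end{equation}
for intervals $I$ with $\rho\le|I|\le1$. Also, a dyadic square of side $\rho$
which meets $S$ has $\pi$-measure $\lesssim\rho^{\alpha+\beta}$, and
$\rho^{\alpha+\beta}$ is the mass that $\pi_1\times\pi_2$ puts on its corner.

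Write the direction $\vartheta'$ as $x+\lambda y=0$. By
Proposition~\ref{shape}(i) for $(\omega,\omega'')$, the map $A_{0,m}$, with the
new coordinates on its domain, is a scalar multiple of a matrix $M$ with
$\|M\|,\|M^{-1}\|\le2^{o(n)}$. The line $A_{0,m}\vartheta'$ has law $\nu$. Thus
$\lambda$ has the law of $\varphi(\vartheta)$, where $\vartheta$ has law $\nu$
and $\varphi$ is the M\"obius function determined by $M^{-1}$.

Suppose that $S'$ is not empty. Then $A_{0,m}$ contracts both $\vartheta'$ and
$\vartheta''$ by $2^{-\chi m+o(n)}$. Since it preserves area, the angle between
these lines is at most $2^{-(\xi-\eta)n+o(n)}$. So $|\lambda|\le\Lambda$ for
some $\Lambda=2^{o(n)}$ with $\Lambda\ge1$, and $R$ meets at most $2^{o(n)}$
rectangles of the $(\xi,\eta)$ grid of $\vartheta'$. Comparing measures again,
we cover $S'$ by $\lesssim\rho^{-\alpha}$ rectangles of the $(\xi,\eta-w)$ grid
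of $\vartheta'$. On each of them, $x+\lambda y$ varies by $O(\rho)$. Hence the
image of $\pi_1\times\pi_2$ under $x+\lambda y$ gives mass $\gtrsim\pi(S')$ to
a union of $\lesssim\rho^{-\alpha}$ intervals of length $\rho$.

For a finite measure $\sigma$ on the line, the Fej\'er kernel shows that
\begin{equation}
\label{fejer}
(\sigma\times\sigma)\{|z-z'|\le r\}\asymp
r\int_{|\tau|\le1/r}|\hat\sigma(\tau)|^2\,d\tau.
\end{equation}
Let $0\le\psi\le1$ be $1$-Lipschitz, equal to $1$ on $[-\Lambda,\Lambda]$, and
supported in $[-2\Lambda,2\Lambda]$. We apply the Cauchy-Schwarz inequality
over the intervals and then over $\omega'$, and obtain
\begin{equation}
\label{large}
\rho^\alpha\lesssim\rho\int_{|\tau|\le1/\rho}|\hat\pi_1(\tau)|^2\,
E\left[\psi(\lambda)|\hat\pi_2(\lambda\tau)|^2\right]d\tau.
\end{equation}

The expectation here equals
\[
\int\!\!\int E\left[\psi(\lambda)e^{i\lambda\tau(y-y')}\right]
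d\pi_2(y)\,d\pi_2(y'),
\]
which is always $\lesssim1$. Suppose that $|\tau|\ge\rho^{-1/2}$. By
(\ref{frostman}), the pairs with $|y-y'|\le\rho^{1/4}$ contribute
$\lesssim\rho^{\beta/4}$. For the other pairs we use (\ref{decay}) with
$r=\psi\circ\varphi$, after changing $\varphi$ smoothly where
$|\varphi|>3\Lambda$. The norms in its hypotheses are at most $2^{o(n)}$, as is
$1/|\varphi'|$ on the support of $r$. So these pairs contribute
$\lesssim\rho^{\epsilon_0/4}$. By (\ref{frostman}) and (\ref{fejer}),
$\int_{|\tau|\le1/r}|\hat\pi_1|^2\lesssim r^{\alpha-1}$ for $\rho\le r\le1$.
Thus the right side of (\ref{large}) is
\[
\lesssim\rho^\alpha
\left(\rho^{(1-\alpha)/2}+\rho^{\beta/4}+\rho^{\epsilon_0/4}\right).
\]
This is a contradiction if $\epsilon$ is small enough.\qed

{\it Proof of Proposition~\ref{proj}}: We always have
$G(\xi,\eta)\le G(\xi,\xi)+\xi-\eta$ for $\eta\le\xi$. Let $\Omega$ be the open
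subset of $\{0<\eta<\xi<1\}$ where this inequality is strict. By Rademacher's
theorem, for almost every $\xi$, the function $G$ is differentiable at
$(\xi,\eta)$ for almost every $\eta$. Take such a $\xi$, and suppose that
$\beta>0$ at a point of differentiability $(\xi,\eta)$ with $\eta<\xi$. By
(\ref{submod}), $\beta>0$ at $(\xi,\eta')$ for almost every
$\eta'\in(\eta,\xi)$. By Lemma~\ref{flux}, $\alpha=1$ at these points, and so
$(\xi,\eta)\notin\Omega$. Thus $\partial G/\partial\xi=0$ almost everywhere on
$\Omega$. It follows that $G$ is constant on each segment in $\Omega$ along
which $\eta$ is fixed.

Given $0<\eta<\xi<1$, let $s$ be the largest number in $[\eta,\xi]$ with
$G(s,\eta)=G(s,s)+s-\eta$. Then $G(\xi,\eta)=G(s,\eta)$, and so
\[
G(\xi,\eta)\ge\min_{\eta\le s\le\xi}\{G(s,s)+s-\eta\}.
\]
By continuity, this holds for $0\le\eta\le\xi\le1$. This contradicts the
failure of the proposition on $\ev$.\qed

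\section{Recovering the Recent Matrices}

Suppose from now on that Proposition~\ref{key} fails along some sequence of
moduli and starting points. We identify $X_m$ with its representative in
$[0,q)^2$. Let ${\cal T}$ be the set of rational multiples of $t_0$ in
$[0,t_0]$. For $t'\le t$ in ${\cal T}$, write $X(t)$, $\vartheta(t)$,
$A(t',t)$, and $Y(t',t)$ for the objects with indices $\lfloor t'n\rfloor$ and
$\lfloor tn\rfloor$.

Apply Lemma~\ref{condition} afresh, to the events in Proposition~\ref{key} and
to the following countable list, with times in ${\cal T}$ and rational $s$,
$\xi$, and $\eta$:
\begin{itemize}
\item the variables $\iota([X(t)]_s)/n$ and $\iota([X(t)]_s,A(t',t))/n$;
\item the error terms of Proposition~\ref{shape} for the steps from time
$\lfloor tn\rfloor$ on, as described above;
\item the least $\epsilon\ge0$ for which the inequality in
Proposition~\ref{proj} holds for $X(t)$ and $\vartheta(t)$.
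\end{itemize}
By (\ref{transfer}), the limits
\[
F(s,t)=\lim_{n\to\infty}{H^*([X(t)]_s)\over n},\qquad
J(s,t,\ell)=\lim_{n\to\infty}{H^*(A(t-\ell,t)\mid[X(t)]_s)\over n}
\]
exist. Changing a time index or $\lfloor sn\rfloor$ by $1$ changes these
entropies by $O(1)$, because the old and new variables determine each other up
to a bounded number of choices. So $F$ and $J$ extend to Lipschitz functions of
real $0\le s\le1$ and $0\le\ell\le t\le t_0$. Note that $F\ge0$, that $J\ge0$,
and that $J$ is non-decreasing in $s$. For times in ${\cal T}$, monotonicity
gives, uniformly in $s$ and on $\ev$,
\begin{equation}
\label{conc}
\iota([X(t)]_s)=Fn+o(n),\qquad
\iota([X(t)]_s,A(t-\ell,t))=(F+J)n+o(n).
\end{equation}
Our assumption says that $F(0,t_0)<2$.

Put $s^*(t)=\min(\chi t,1)$ in Case I and $s^*(t)=1$ in Case II. In this
section and the next, $L=\chi\ell$.

\begin{lemma}
\label{noise}
There exists $c_0>0$ such that $F(s,t)-F(s',t)\ge c_0(s'-s)$ whenever
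$0\le s\le s'\le s^*(t)$.
\end{lemma}

\begin{lemma}
\label{growth}
Let $0<\ell\le t$. If $L\le s<1-L$, then
\begin{equation}
\label{interior}
F(s,t)\ge h\ell-J(s,t,\ell)+\min_{|r-s|\le L}\{F(r,t-\ell)+r-s+L\}.
\end{equation}
If $L<1$, then
\begin{equation}
\label{boundary}
F(0,t)\ge\hh\ell-J(0,t,\ell)+\min_{0\le r\le L}\{F(r,t-\ell)+r\}.
\end{equation}
\end{lemma}

\begin{lemma}
\label{recover}
Suppose that $F$ is differentiable at an interior point $(s,t)$ and that
$u=-\partial F/\partial s$ satisfies $0<u<2$ there. Then $J(s,t,\ell)=0$ for
all sufficiently small $\ell>0$.
\end{lemma}

By continuity, it is enough to prove each inequality below for times in
${\cal T}$. References to (i)--(iv) are to Proposition~\ref{shape}.

{\it Proof of Lemma~\ref{noise}}: Let $t''<t'\le t$, put $s=\chi(t-t')$ and
$s'=\chi(t-t'')$, and suppose that $s'<1$. Write $g=A(t'',t')$ and
$Y=Y(t'',t')$. Let ${\cal F}$ be generated by $X_0$, $g$, and the steps outside
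the period from $t''$ to $t'$. Note that ${\cal F}$ determines
$\vartheta(t'')$. Given ${\cal F}$, the point $X(t)$ is a known vector plus
$A(t',t)Y$, and the latter has length at most $2^{s'n+o(n)}$. So ${\cal F}$
nearly determines $[X(t)]_{s'}$.

Suppose that, for the same data ${\cal F}$, two values of $Y$ give the same
square $[X(t)]_s$. Write their difference as $gz$. Since $s'<1$, reduction mod
$q$ plays no role, and $|A(t'',t)z|\le2^{sn+1}$. By (i), the component of $z$
perpendicular to $\vartheta(t'')$ is at most $2^{(s-s')n+o(n)}$. By (ii), the
other component is at most $2^{(s'-s)n+o(n)}$. By (i) again,
$|gz|\le2^{o(n)}$. Thus $[X(t)]_s$ and ${\cal F}$ nearly determine $Y$. Using
(iii) and (\ref{transfer}), we get
\[
H^*([X(t)]_s\mid[X(t)]_{s'})\ge H^*(Y\mid{\cal F})-o(n)
=(\hh-h)(t'-t'')n-o(n).
\]
This proves the lemma for $s'\le\min(\chi t,1)$, with the constant
$(\hh-h)/\chi$. It is positive by Lemma~\ref{entropies}.

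In Case II, let $\chi t\le s<s'<1$. Let $V'$ be the part of the sum $V$ with
$(s-\chi t)n\le Ki<(s'-\chi t)n$. Let ${\cal F}$ be generated by the other bits
and all the steps. Given ${\cal F}$, the point $X(t)$ is a known vector plus
$V'A(0,t)e_1$. By (iv), ${\cal F}$ nearly determines $[X(t)]_{s'}$, while
${\cal F}$ and $[X(t)]_s$ nearly determine $V'$. Since
$H^*(V'\mid{\cal F})=(s'-s)n/K+o(n)$, the lemma holds in this range with the
constant $1/K$.\qed

In the next two proofs, $t'=t-\ell$, $g=A(t',t)$, and $Y=Y(t',t)$. We let
${\cal A}$ be generated by the steps from time $\lfloor t'n\rfloor$ on, and we
let $R_{\xi,\eta}$ be the rectangle containing $X(t')$ in the $(\xi,\eta)$ grid
of $\vartheta(t')$. Under $P$, the point $X(t')$ is independent of ${\cal A}$.
So Proposition~\ref{proj}, (\ref{transfer}), and (\ref{conc}) give
\begin{equation}
\label{rect}
H^*(R_{\xi,\eta}\mid{\cal A})\ge
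n\min_{\eta\le r\le\xi}\{F(r,t')+r-\eta\}-o(n).
\end{equation}
This holds first for rational $\eta\le\xi$, and then for real ones by the
Lipschitz property.

{\it Proof of Lemma~\ref{growth}}: Since $H^*(g)=h\ell n+o(n)$, we have
\begin{equation}
\label{chain}
nF(s,t)=n(h\ell-J(s,t,\ell))+H^*([X(t)]_s\mid g)+o(n).
\end{equation}
By (i), $g^{-1}$ maps a square of side $2^{sn}$ into a rectangle with sides
$2^{(s+L)n+o(n)}$ along $\vartheta(t')$ and $2^{(s-L)n+o(n)}$ across it. As
$s+L<1$, reduction mod $q$ cuts this rectangle into a bounded number of pieces.
Thus ${\cal A}$ and $[X(t)]_s$ nearly determine $R_{s+L,s-L}$, and
\[
H^*([X(t)]_s\mid g)\ge H^*([X(t)]_s\mid{\cal A})\ge
H^*(R_{s+L,s-L}\mid{\cal A})-o(n).
\]
Now (\ref{interior}) follows from (\ref{rect}) and (\ref{chain}).

For (\ref{boundary}), let ${\cal A}'\subseteq{\cal A}$ be generated by $g$ and
the steps from time $\lfloor tn\rfloor$ on. It determines $\vartheta(t')$. We
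have $X(t')=g^{-1}X(t)-g^{-1}Y\pmod q$. By (ii), ${\cal A}'$ and $X(t)$ nearly
determine $R_{L,0}$. Hence
\begin{align*}
H^*(X(t)\mid g)&\ge H^*(R_{L,0}\mid{\cal A}')
+H^*(X(t)\mid R_{L,0},{\cal A}')-o(n)\\
&\ge H^*(R_{L,0}\mid{\cal A})+H^*(X(t)\mid X(t'),{\cal A}')-o(n).
\end{align*}
On $\ev$ we have $|Y|<q/2$. So the last entropy equals
$H^*(Y\mid X(t'),{\cal A}')$, which is $(\hh-h)\ell n+o(n)$ by (iii) and
(\ref{transfer}). Use (\ref{rect}) and (\ref{chain}) with $s=0$.\qed

{\it Proof of Lemma~\ref{recover}}: We first show the following. If
$0<\ell'<\ell<t$, $L<s<1-L$, and $J(s,t,\ell')>0$, then
\begin{equation}
\label{hair}
2\min_{s-L\le r\le s}\{F(r,t')-F(s,t')+r-s+L\}
\le F(s,t)-F(s+L,t)+2\chi\ell'.
\end{equation}

Put $g_0=A(t-\ell',t)$, $Q=[X(t)]_s$, and $T=(g,g_0,[X(t')]_s)$. Let $e$ be a
unit vector along the major axis of the image of the unit disk under $g$. On
$\ev$ we have $|Y|\le2^{sn+o(n)}$. So $T$ determines a tube mod $q$ which
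contains $Q$. The tube has direction $e$, width $2^{sn+o(n)}$, and length
$2^{(s+L)n+o(n)}$. This length is much smaller than $q$.

By (i), ${\cal A}$, $[X(t')]_s$, and $Q$ nearly determine $R_{s,s-L}$. Therefore
\[
H^*(Q\mid T)\ge H^*(Q\mid{\cal A},[X(t')]_s)\ge
H^*(R_{s,s-L}\mid{\cal A})-H^*([X(t')]_s)-o(n).
\]
By (\ref{rect}), $2H^*(Q\mid T)/n$ is at least the left side of (\ref{hair}),
up to $o(1)$.

Now form a Markov chain $T_1,Q_1,T_2,Q_2$ in which each of $(T_1,Q_1)$,
$(T_2,Q_1)$, and $(T_2,Q_2)$ has the law of $(T,Q)$ under $P^*$. We expand
$H(Q_1,T_2,Q_2\mid T_1)$ in two orders. The order $Q_1,T_2,Q_2$ gives
$2H^*(Q\mid T)+H^*(T\mid Q)$. The order $Q_2,T_2,Q_1$ gives at most
$H(Q_2\mid T_1)+H^*(T\mid Q)+H(Q_1\mid T_1,T_2)$. Thus
\begin{equation}
\label{twotubes}
2H^*(Q\mid T)\le H(Q_2\mid T_1)+H(Q_1\mid T_1,T_2).
\end{equation}
The two tubes meet, so $T_1$ nearly determines the dyadic square of side
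$2^{\lfloor(s+L)n\rfloor}$ containing $Q_2$. Hence
\[
H(Q_2\mid T_1)\le n(F(s,t)-F(s+L,t))+o(n).
\]
If the angle between the tubes is at least $2^{-2\chi\ell'n}$, then their
intersection contains at most $2^{2\chi\ell'n+o(n)}$ possible squares $Q_1$. So
(\ref{hair}) follows from (\ref{twotubes}) once we show that a smaller angle
has probability $o(1)$.

Since $g_0^{-1}e=A(t',t-\ell')g^{-1}e$ and $|g^{-1}e|=1/\|g\|$, we have
$|g_0^{-1}e|\le2^{-\chi\ell'n+o(n)}$ on $\ev$. Let $e'$ be the direction of
$T_1$. If the angle is smaller than $2^{-2\chi\ell'n}$, then the matrix $g_0$
belonging to $T_2$ satisfies
\[
|g_0^{-1}e'|\le2^{-\chi\ell'n+o(n)},\qquad
|g_0^{-1}e'^\perp|\le2^{\chi\ell'n+o(n)}.
\]
If $g_0$ and $\tilde g_0$ in $GL_2(\grpz)$ both satisfy these bounds, then
$\|g_0^{-1}\tilde g_0\|\le2^{o(n)}$. So $g_0$ lies in a set of $2^{o(n)}$
matrices determined by $T_1$. Write $F=F(s,t)$ and $J=J(s,t,\ell')$. By
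(\ref{conc}), each value of $(Q,g_0)$ has $P^*$-probability at most
$2^{-(F+J)n+o(n)}$, and $Q$ takes at most $2^{Fn+o(n)}$ values on $\ev$. Except
with probability $o(1)$, the value $Q_1$ therefore has $P^*$-probability at
least $2^{-(F+J/2)n}$. In that case, given $T_1$ and $Q_1$, each value of the
matrix $g_0$ belonging to $T_2$ has probability at most $2^{-Jn/2+o(n)}$. Since
$J>0$, a smaller angle has probability $o(1)$. This proves (\ref{hair}).

At the point in the lemma, take $\ell'=\min(u,2-u)\ell/4$ and let $\ell\to0$.
The left side of (\ref{hair}) is $2\min(1,u)L+o(\ell)$. The right side is
$uL+\min(u,2-u)L/2+o(\ell)$. Since $2\min(1,u)-u=\min(u,2-u)>0$, the inequality
fails for all small $\ell$. Thus $J(s,t,\ell')=0$ for all small $\ell'$.\qed

\section{A Comparison Argument}

{\it Proof of Proposition~\ref{key}}: Fix $0<\kappa'<2/t_0$. Put
$\delta=h/(2\chi)$, so that $0\le\delta\le1$. Let
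\[
\Phi_1=\kappa't-s,\qquad\Phi_2=2(1-s),\qquad\Phi_3=(1+\delta)(\chi t-s).
\]
Let $\Phi=\min(\Phi_1,\Phi_2,\Phi_3)$ in Case I and $\Phi=\min(\Phi_1,\Phi_2)$
in Case II. Each $\Phi_i$ has the form $c+\tau t-us$ with
$\tau\le h+\chi\min(u,2-u)$. For $\Phi_1$ this holds because
$\kappa'<\hh\le h+\chi$, and for $\Phi_3$ there is equality. It follows that
\begin{equation}
\label{barrier}
h\ell+\min_{|r-s|\le L}\{\Phi(r,t-\ell)+r-s+L\}\ge\Phi(s,t).
\end{equation}
Define
\[
\mu(t)=\min_{0\le s\le1}\{F(s,t)-\Phi(s,t)\}.
\]
This function is Lipschitz, and $\mu(0)\ge0$. We shall show that $\mu'(t)\ge0$
for almost every $t$ with $\mu(t)<0$.

By Rademacher's theorem, we may assume that $0<t<t_0$, that $\mu'(t)$ exists,
and that $F$ is differentiable at $(r,t)$ for almost every $r$. Let $s$ attain
the minimum. Then $0\le F(s,t)<\Phi(s,t)$. By the form of $\Phi$, this implies
$s<s^*(t)$ and
\[
F(s,t)-F(s^*(t),t)<2(s^*(t)-s).
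\]
So there is a point of differentiability $(r,t)$ with $s<r<s^*(t)$ at which
$-\partial F/\partial s<2$. By Lemma~\ref{noise}, $-\partial F/\partial s>0$
there. By Lemma~\ref{recover} and the monotonicity of $J$, we have
$J(s,t,\ell)=0$ for all small $\ell$.

Note that $F(\cdot,t-\ell)\ge\Phi(\cdot,t-\ell)+\mu(t-\ell)$. If $s>0$, then
(\ref{interior}) and (\ref{barrier}) give, for small $\ell$,
\[
F(s,t)\ge\Phi(s,t)+\mu(t-\ell).
\]
If $s=0$, then $\Phi=\Phi_1$ near $(0,t)$, since $\kappa't<2$ and, in Case I,
$\kappa'<(1+\delta)\chi$. Now (\ref{boundary}) gives, for small $\ell$,
\[
F(0,t)\ge\hh\ell+\kappa'(t-\ell)+\mu(t-\ell)\ge\Phi(0,t)+\mu(t-\ell).
\]
In either case $\mu(t)\ge\mu(t-\ell)$, and so $\mu'(t)\ge0$.

It follows that $\mu\ge0$ on $[0,t_0]$. In particular,
$F(0,t_0)\ge\Phi(0,t_0)=\kappa't_0$. Letting $\kappa'$ approach $2/t_0$ gives
$F(0,t_0)\ge2$, which is a contradiction.\qed

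{\it Proof of Theorem~\ref{mainthm}(a)}: Let $m_0=\lfloor2n/\kappa\rfloor$ and
$\epsilon'>0$. By Case I of Proposition~\ref{key}, we can write
$P_{m_0}^x=\pi'+\pi''$, where $\pi'$ and $\pi''$ are non-negative, $\pi''$ has
total mass $o(1)$ uniformly in $x$, and each value of $\pi'$ is at most
$2^{-(2-\epsilon')n}$. Then $\|\pi'\|_2\le2^{-(1-\epsilon'/2)n}$. By
Lemma~\ref{gap} and the Cauchy-Schwarz inequality,
\begin{equation}
\label{finish}
\|P_{m_0+jr}^x-U\|\le q\lambda_0^r\|\pi'\|_2+o(1)
\le2^{\epsilon'n/2}\lambda_0^r+o(1).
\end{equation}
This approaches $0$ if $r=\lceil\epsilon'n/\log(1/\lambda_0)\rceil$. Since
$\epsilon'$ is arbitrary, the theorem follows.\qed

\section{Most Starting Points and an Example}

{\it Proof of Theorem~\ref{typical}(a)}: Let $m_0=\lfloor2n/\hh\rfloor$ and
$\epsilon'>0$. Use Case II of Proposition~\ref{key} with $K>3/\epsilon'$. Each
value of $V$ has probability $2^{-\lceil n/K\rceil}$, and so
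\[
-\log P_{m_0}^{X_0}(X_{m_0})\ge\iota(X_{m_0})-\lceil n/K\rceil.
\]
Hence $P_{m_0}^{X_0}(X_{m_0})\le2^{-(2-\epsilon')n}$ with probability
approaching $1$, uniformly in $x$. If we now choose $x$ uniformly, then $X_0$
is uniform. So the decomposition used in (\ref{finish}) is available for every
starting point, with the mass of $\pi''$ approaching $0$ on average. Averaging
(\ref{finish}) proves the theorem.\qed

{\it Proof of Corollary~\ref{example}}: Here
\[
A_m=\begin{pmatrix}a_m&-1\\1&0\end{pmatrix},\qquad b_m=(c_m,0).
\]
The two matrices are hyperbolic and have no common eigenvector, so (A) holds.
Condition (B) holds with $k=2$, since the differences include $(1,0)$ and
$(5,1)$.

The first column of $A_{0,m}$ is $(z_m,z_{m-1})$, where $z_{-1}=0$, $z_0=1$,
and $z_{m+1}=a_mz_m-z_{m-1}$. By induction, $a_m-1/2\le z_{m+1}/z_m\le a_m$. So
$A_{0,m}$ determines $a_{m-1},\dots,a_0$, and $h=1$. The same bounds give
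$\log4.5\le\chi\le\log\sqrt{30}$.

Now fix the $a_m$, and run the recurrence over the integers with two different
sequences $(c_m)$. Let $y_m$ be the difference of the solutions. If
$|y_m|\ge|y_{m-1}|+1$, then
\[
|y_{m+1}|\ge5|y_m|-|y_{m-1}|-3\ge|y_m|+1.
\]
So once $y_m$ is nonzero, it stays nonzero. Thus $(A_{0,m},Y_{0,m})$ determines
all the steps, and $\hh=\log6$. Since $4.5\sqrt2>6$, we have
$\kappa=\hh=\log6$. Apply Theorems \ref{mainthm}(a) and \ref{typical}(b).\qed

The same computation applies if $c_m$ is uniform on $\{0,1,2,3\}$. Then
$\hh=3$, while $\kappa=\chi+1/2\le\log\sqrt{60}<3$. For this process, most
starting points need $\log_8(q^2)$ steps, and the origin needs more by a
constant factor.

Several problems are left for further study. Our argument gives no bound on
the width of the cutoff beyond $o(\log q)$. In dimension $3$ or more, a tube
reveals only part of the recent matrices, so Lemma~\ref{recover} would need a
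replacement. Finally, the noise is essential in Lemma~\ref{noise}, and we do
not settle whether the linear process with $b_m=0$ has a cutoff on the nonzero
vectors mod $p$ along all primes $p$.

\begin{thebibliography}{99}

\bibitem{asci} C. Asci, Generating uniform random vectors,
{\it J. Theoret. Probab.} {\bf 14} (2001), 333--356.

\bibitem{bh} T. B\'enard and W. He, Multislicing and effective equidistribution
for random walks on some homogeneous spaces, arXiv:2409.03300.

\bibitem{bl} C. Bordenave and H. Lacoin, Cutoff at the entropic time for random
walks on covered expander graphs, arXiv:1812.06769.

\bibitem{bougerol} P. Bougerol and J. Lacroix, {\it Products of Random Matrices
with Applications to Schr\"odinger Operators}, Birkh\"auser, 1985.

\bibitem{bflm} J. Bourgain, A. Furman, E. Lindenstrauss, and S. Mozes,
Stationary measures and equidistribution for orbits of nonabelian semigroups on
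the torus, {\it J. Amer. Math. Soc.} {\bf 24} (2011), 231--280.

\bibitem{burger} M. Burger, Kazhdan constants for $SL(3,\grpz)$,
{\it J. Reine Angew. Math.} {\bf 413} (1991), 36--67.

\bibitem{cdg} F. Chung, P. Diaconis, and R. Graham, Random walks arising in
random number generation, {\it Ann. Probab.} {\bf 15} (1987), 1148--1165.

\bibitem{cswz} A. Cohen, P. Shmerkin, H. Wang, and D. Zakharov, Spread-out
Furstenberg sets II: general configurations and fractal restricted projections,
arXiv:2610.13682.

\bibitem{dm} B. Dubail and L. Massouli\'e, Accelerating abelian random walks
with hyperbolic dynamics, arXiv:2106.10079.

\bibitem{ev} S. Eberhard and P. Varj\'u, Mixing time of the
Chung-Diaconis-Graham random process, {\it Probab. Theory Related Fields}
{\bf 179} (2021), 317--344.

\bibitem{gk} K. Golubev and A. Kamber, Cutoff on graphs and the Sarnak-Xue
density of eigenvalues, arXiv:1905.11165.

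\bibitem{hil} M. Hildebrand, A lower bound for the Chung-Diaconis-Graham random
process, {\it Proc. Amer. Math. Soc.} {\bf 137} (2009), 1479--1487.

\bibitem{hm} M. Hildebrand and J. McCollum, Generating random vectors in
$(\grpz/p\grpz)^d$ via an affine random process, {\it J. Theoret. Probab.}
{\bf 21} (2008), 802--811.

\bibitem{kv} V. Kaimanovich and A. Vershik, Random walks on discrete groups:
boundary and entropy, {\it Ann. Probab.} {\bf 11} (1983), 457--490.

\bibitem{li} J. Li, Fourier decay, renewal theorem and spectral gaps for random
walks on split semisimple Lie groups, {\it Ann. Sci. \'Ec. Norm. Sup\'er.}
{\bf 55} (2022); numbering as in arXiv:1811.06484.

\bibitem{lp} E. Lubetzky and Y. Peres, Cutoff on all Ramanujan graphs,
{\it Geom. Funct. Anal.} {\bf 26} (2016), 1190--1216.

\bibitem{ls} E. Lubetzky and A. Sly, Explicit expanders with cutoff phenomena,
{\it Electron. J. Probab.} {\bf 16} (2011), 419--435.

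\bibitem{margulis} G. Margulis, Explicit constructions of expanders,
{\it Problemy Peredachi Informatsii} {\bf 9} (1973), no.~4, 71--80.

\bibitem{orponen} T. Orponen, On the projections of Ahlfors regular sets in the
plane, arXiv:2410.06872.

\bibitem{os} T. Orponen and P. Shmerkin, Spread-out Furstenberg sets I: the
sticky case, arXiv:2610.13677.

\bibitem{ozawa} N. Ozawa, An entropic proof of cutoff on Ramanujan graphs,
arXiv:2009.00837.

\bibitem{wolff} T. Wolff, An improved bound for Kakeya type maximal functions,
{\it Rev. Mat. Iberoamericana} {\bf 11} (1995), 651--674.

\end{thebibliography}

\end{document}
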